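\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oo}{\mathfrak o}
\newcommand{\CF}{\mathfrak S}
\newcommand{\HC}{\mathcal C}
\newcommand{\EE}{\mathfrak E}
\newcommand{\Jac}{\mathcal J}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\hh}{\mathsf h}
\newcommand{\epx}[1]{\mathsf e\left[#1\right]}
\renewcommand{\phi}{\varphi}

\title{The Maass lift for general level and degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

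\begin{abstract}
Consider the Siegel, Hermitian, quaternionic or exceptional tube domain of degree $r\ge 2$ over a totally real field. We define its Maass space as the space of holomorphic cusp forms, of all levels, whose Fourier coefficients depend only on the genus of the index. Under a mild condition on the weight, we show that every Hilbert cusp form, however ramified, has an explicit lift to this space, that the lifts span it with multiplicity one, and that their Petersson norms are given by products of $L$-values. This removes the restriction on supercuspidal components from the liftings of Ikeda--Yamana and Kim--Yamauchi, and extends the period formula conjectured by Ikeda to all levels. In level one, it shows that a Siegel cusp form of degree $r$ and weight at least $(r+3)/2$ whose coefficients are genus invariants is a linear combination of Ikeda lifts.
\end{abstract}

\maketitle

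\section{Introduction}

The classical theory of the Saito--Kurokawa lift \cite{EZ,KoS} consists of three statements. An explicit Fourier series built from an elliptic cusp form is a Siegel cusp form of degree two. The forms so obtained are recognized by relations among their Fourier coefficients, which define the Maass space. Finally, the Petersson norm of a lift is a special $L$-value. These statements underlie the applications to the Bloch--Kato conjecture \cite{Br,Kl}, for which one wants them at every level.

For an imaginary quadratic field of discriminant $-D$, the Hermitian analogue in degree two is due to Kojima \cite{Koj} and Krieg \cite{Kr}. For every level $N$ prime to $D$, Vu \cite{Vu} and Berger--Klosin \cite{BK} established respectively the first and the second isomorphism in
\[
\mathfrak M^+_{k-1}(DN,\chi)\ \xrightarrow{\ \sim\ }\ \mathfrak J^*_{k,1}(N)\ \xrightarrow{\ \sim\ }\ \mathfrak M^*_k(N),
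\]
which links plus forms, special Jacobi forms and the Hermitian Maass space. In degree two one can also use the theta correspondence \cite{PS}. That tool is not available in higher degree, where the three statements stand as follows.

\begin{enumerate}
\item \emph{Existence.} Ikeda constructed Siegel and Hermitian lifts of level one \cite{I2,I4}. Quaternionic and exceptional analogues followed \cite{Y2,KY1}. Ikeda--Yamana \cite{IY} for symplectic groups, and Kim--Yamauchi \cite{KY2} for $E_7$, allow higher level provided that no local component is supercuspidal. For unitary groups general components are allowed by Yamana \cite{Y3} and Takeda \cite{Ta}. The endoscopic classification \cite{Ar} gives multiplicities for classical groups, but does not give Fourier coefficients.
\item \emph{Image.} For Siegel forms of level one over $\Q$, Kohnen--Kojima \cite{KoKo} and Yamana \cite{Y1} describe the image by linear relations which encode the Siegel series.
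\item \emph{Norm.} The formula conjectured by Ikeda \cite{I3,I4} was proved in level one over $\Q$ by Katsurada--Kawamura \cite{KK} and Katsurada \cite{Kat}, and its $E_7$ analogue in \cite{KKY}. Higashitani \cite{Hi} treats Hermitian lifts of odd degree and level one over totally real fields.
\end{enumerate}

In this paper we prove all three statements for all levels, all degrees and all totally real fields, on the four families of domains at once (Theorem \ref{thm:main}). We define the Maass space $\CF^*_\kappa$ by asking only that the Fourier coefficients at every cusp be constant on genera of some level. We then obtain a multiplicity-free decomposition
\[
\CF^*_\kappa=\bigoplus_\sigma\ {\bigotimes_v}'\ \Pi(\sigma_v),
\]
where $\sigma$ runs over all holomorphic cuspidal representations of the appropriate weight $k$ of $\mathrm{SL}_2$, or of its double cover in the Siegel case. (For Siegel forms of odd degree the Maass space is zero.) The local representation $\Pi(\sigma_v)$ is an explicit space of square-integrable functions $\phi_v$ on Hermitian matrices. The lift has Fourier coefficients $c_\sigma(\det B)\prod_v\phi_v(B)$, and its Petersson norm is essentially the product of the $L^2$-norms of the $\phi_v$. At places where the domain is unramified, level $\Gamma_0(\mathfrak n)$ lifts to level $\Gamma_0(\mathfrak n)$ (Proposition \ref{prop:level}). To our knowledge the characterization by genus invariance is new in higher degree even for $\mathrm{Sp}_{2r}(\Z)$ (Corollary \ref{cor:siegel}). We work with simply connected groups and integral weights $\kappa$, and assume $k\ge2$; see \eqref{eq:weight}.

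There are two difficulties. The first is that, for supercuspidal $\sigma_v$, there is no degenerate principal series in which to look for $\Pi(\sigma_v)$. We avoid it by putting compactly supported functions at the ramified places, a device modelled on the proofs of converse theorems \cite{CPS}. At the unramified places we use the Fourier--Jacobi method of Ikeda and Yamana \cite{I1,I2,IY}. The local representations then come out of the norm formula, which we prove by averaging norms of Fourier--Jacobi coefficients as Kohnen and Skoruppa \cite{KoS} did in degree two. Their $L^2$-models resemble those of the small representations in \cite{KS}. The second difficulty is that genus invariance says nothing directly about Hecke eigenvalues. In the Siegel case we recover them from a relation in the Iwahori--Hecke algebra.

Section \ref{sec:forms} fixes the notation and defines the Maass space. Section \ref{sec:local} contains the local computations. We construct the lift in Section \ref{sec:construction}, show in Section \ref{sec:char} that it accounts for the whole Maass space, and compute norms in Section \ref{sec:norm}. The main theorem and its consequences are in Section \ref{sec:main}.

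\section{Modular forms, Maass space and Jacobi forms}\label{sec:forms}

Let $E$ be a totally real field with adele ring $\A$. Let $\psi$ be the character of $\A/E$ which equals $\epx{x}=\exp(2\pi i\sum_{v\mid\infty}x_v)$ on $E_\infty$. At a finite place $v$ we write $\oo_v,\varpi,q$ for the integers, a uniformizer and the size of the residue field. Additive Haar measures are self-dual, and Petersson products are taken with respect to probability measures. Powers with an exponent $k=(k_v)_{v\mid\infty}$ are products over the real places.

\subsection{Tube domains}

Let $C$ be a totally definite composition algebra over $E$, of dimension $d\in\{1,2,4,8\}$. Let $\eta$ be the quadratic character of $C/E$ if $d=2$, and the trivial character otherwise. Fix $r\ge2$, with $r\le3$ if $d=8$. Let $J$ and $J'$ be the spaces of Hermitian matrices over $C$ of sizes $r$ and $r-1$, with trace pairing $(\ ,\ )$. We write $J^\times$ for the locus $\det\ne0$, and $J^+$ for the totally positive elements of $J(E)$. In block form,
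\[
B=(S,b,t)=\begin{pmatrix}S&b\\ b^*&t\end{pmatrix},\qquad \det B=\det S\cdot(t-S^{-1}[b]),
\]
where $S\in J'$, $b\in C^{r-1}$ and $t\in E$.

Let $G$ be the simply connected group of the tube domain attached to $J$. It is $\mathrm{Sp}_{2r}$, $\mathrm{SU}(r,r)$ or $\mathrm{Spin}^*(4r)$ for $d=1,2,4$, and $E_{7,3}$ for $d=8$, $r=3$. Let $P=MN$ be its Siegel parabolic subgroup, with $n:J\xrightarrow{\sim}N$. We let $M$ act on $J$ by the contragredient of conjugation, so that $\det(uB)=\nu(u)^{-2}\det B$ for a character $\nu$. The group $L=\ker\nu$ is simply connected and is generated by the elementary row-and-column operations. Let $L'$ be the subgroup generated by those involving only the first $r-1$ indices.

The last diagonal entry determines a subgroup $G_1\cong\mathrm{SL}_2$, with unipotent elements $n_1(z),\bar n_1(z)$ and torus elements $\hh(a)$. We have $M=L\rtimes\{\hh(a)\}$, and the points of $L$, $N$ and $G_1$ over a field generate those of $G$. The Jacobi group is $\Jac=G_1\ltimes U$, where $U$ is the unipotent radical of the standard maximal parabolic subgroup whose Levi factor contains $L'\times G_1$.

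The stabilizer $H_B\subset L$ of $B\in J^\times$ is $\mathrm{SO}(B)$ if $d=1$. It is simply connected and almost simple if $d\ge2$, and then $L(E_v)$ is transitive on the matrices of given nonzero determinant for every finite $v$. We use weak approximation and the Hasse principle for $H_B$, and strong approximation for simply connected groups, as in \cite{PR}.

A finite place $v$ is \emph{good} if $\psi_v$ has conductor $\oo_v$ and $C_v$ has a maximal order which is self-dual for the trace form. Then $G(\oo_v)$ is hyperspecial, and every element of $J(\oo_v)$ or $J'(\oo_v)$ can be diagonalized by integral elementary operations. Its \emph{corank} is the least number of non-units on such a diagonal. Throughout, $\Sigma$ is a nonempty finite set of finite places containing those which are not good. We put $E_\Sigma=\prod_{v\in\Sigma}E_v$ and $K^\Sigma=\prod_{v\notin\Sigma}G(\oo_v)$.

\subsection{The Maass space}

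Fix an integral weight $\kappa=(\kappa_v)_{v\mid\infty}$ and put $k=\kappa-d(r-1)/2$. We assume throughout that
\begin{equation}\label{eq:weight}
k_v\ge2\text{ for all }v,\text{ and if $k$ is integral then all $k_v$ have the same parity.}
\end{equation}
Let $\CF_\kappa$ be the space of holomorphic cusp forms of weight $\kappa$ for all congruence subgroups of $G(E)$. The action $\gamma F=F|_\kappa\gamma^{-1}$ extends to an admissible unitary representation of $G(\A_f)$. We normalize Fourier coefficients by
\[
F(Z)=\sum_{B\in J^+}(\det B)^{(k-1)/2}A_F(B)\,\epx{(B,Z)}.
\]

\begin{defn}
The \emph{Maass space} $\CF^*_\kappa$ consists of those $F\in\CF_\kappa$ with the following property. For every $\gamma\in G(E)$ there is an open subgroup $K\subset L(\A_f)$ such that $A_{\gamma F}(B)=A_{\gamma F}(B')$ whenever $B,B'\in J^+$ lie in the same $K$-orbit.
\end{defn}

\begin{lm}\label{lm:inv}
Let $V\subset\CF_\kappa$ be a $G(\A_f)$-submodule.
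\begin{enumerate}
\item $V\subset\CF_\kappa^*$ if and only if each functional $F\mapsto A_F(B)$ on $V$ is invariant under $H_B(\A_f)$. In that case $A_F(lB)=A_F(B)$ whenever $l\in L(\A_f)$ fixes $F$ and $B,lB\in J^+$.
\item It suffices to have invariance under $H_B(E_v)$ for almost all $v$. If $d\ge2$, one place $v$ at which $H_B(E_v)$ is not compact suffices.
\end{enumerate}
\end{lm}

\begin{proof}
For $\gamma\in L(E)$ we have $A_{\gamma F}(B)=A_F(\gamma^{-1}B)$. Let $F\in\CF^*_\kappa$ and $h\in H_B(\A_f)$. Write $h=\gamma l$ with $\gamma\in L(E)$ and $l$ close to $1$. Then $A_{hF}(B)=A_F(\gamma^{-1}B)=A_F(lB)=A_F(B)$.

Conversely, assume the invariance and let $l$ be as in (i). The Hasse principle gives $\gamma\in L(E)$ with $\gamma B=lB$. Then $\gamma^{-1}l\in H_B(\A_f)$, so $A_F(lB)=A_{\gamma^{-1}lF}(B)=A_F(B)$.

The functional is always invariant under $H_B(E)$, so (ii) follows from weak, respectively strong, approximation.
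\end{proof}

A compact open set $D\subset J(E_\Sigma)$ defines a projector $1_D$ on every smooth representation $V$ of $N(E_\Sigma)$. On modular forms it deletes the coefficients with $B\notin D$. We call the Jacquet module $V_B$ for the character $\psi((B,\cdot))$ the \emph{stalk} at $B$. A vector vanishes in $V_B$ exactly when it is killed by $1_D$ for some neighbourhood $D$ of $B$.

\subsection{Hilbert cusp forms}

Let $\tilde G_1$ be $G_1$ if $k$ is integral, and its metaplectic double cover otherwise. The second case occurs when $d=1$ and $r$ is even. Let $\HC_k$ be the space of Hilbert cusp forms $g=\sum_m m^{(k-1)/2}A_g(m)\epx{m\tau}$ of weight $k$ and all levels. We use the following facts about its irreducible $\tilde G_1(\A_f)$-submodules $\sigma=\bigotimes'\sigma_v$.
\begin{enumerate}
\item[(F1)] Each $\sigma_v$ has a \emph{Kirillov model}. This is a unitary realization on locally constant functions in $L^2(\Omega(\sigma_v))$, containing $C_c^\infty(\Omega(\sigma_v))$, in which $n_1(z)$ acts by multiplication by $\psi_v(zm)$. The set $\Omega(\sigma_v)\subset E_v^\times$ is the union of the square classes for which $\sigma_v$ is generic.
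\item[(F2)] $\HC_k$ is multiplicity free. If $\sigma\neq\sigma'$ agree outside $\Sigma$, then the sets $\Omega_\Sigma(\sigma)=\prod_{v\in\Sigma}\Omega(\sigma_v)$ and $\Omega_\Sigma(\sigma')$ are disjoint. Indeed $\sigma$ and $\sigma'$ lie in one global packet, and a local packet has exactly one generic member for each character \cite{LL,Ra,Wa}.
\item[(F3)] Every $\sigma_v$ is tempered, by \eqref{eq:weight} and \cite{Bl,Wa}.
\end{enumerate}

Let $I_1(\mu)$ be the normalized principal series of $\tilde G_1(E_v)$, and $w_1$ the Weyl element. For $f_1\in I_1(\mu)$ let $\xi_{f_1}$ be the Fourier transform of $z\mapsto f_1(w_1n_1(z))$, restricted to $E_v^\times$. If $v$ is good and $\sigma_v$ is spherical, then $\sigma_v$ is a summand of $I_1(\mu_v)$ for a unitary unramified $\mu_v$, which we fix. It is all of $I_1(\mu_v)$ in the metaplectic case. For $v\notin\Sigma$ we use the Kirillov model $f_1\mapsto\xi_{f_1}$. Its spherical unit vector $\xi_v^\circ$ is nonzero on $\oo_v^\times$, with absolute value $1+O(q^{-1/2})$ there.

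Let $\sigma$ be spherical outside $\Sigma$. We identify it with $\bigotimes'\sigma_v$ in such a way that $g=\otimes\xi_v$ satisfies $\langle g,g\rangle=\prod\|\xi_v\|^2$. By uniqueness of Whittaker functionals,
\begin{equation}\label{eq:c}
A_g(m)=c_\sigma(m){\prod_v}'\xi_v(m)
\end{equation}
for certain numbers $c_\sigma(m)$, taken to be zero unless $m\in\Omega(\sigma_v)$ for all $v$. Here and below, the prime means that the factor at $v\notin\Sigma$ is divided by $\xi^\circ_v(m)$ whenever $m\in\oo_v^\times$. Almost all factors are then equal to $1$.

\subsection{Theta decomposition}

For nondegenerate $S\in J'(E_v)$, let $\omega_S$ be the Weil representation of $\tilde G_1\ltimes U$ on Schwartz functions of $b\in C_v^{r-1}$. It is attached to the quadratic form $S^{-1}[b]$, and $N$ acts at the point $b$ by the character belonging to $(S,b,S^{-1}[b])$. Let $\alpha_s$ be the automorphism of $\tilde G_1$ with $n_1(z)\mapsto n_1(z/s)$ and $\bar n_1(z)\mapsto\bar n_1(sz)$. For a representation $\sigma$ of $\tilde G_1$ we put
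\[
\sigma[S]=\omega_S\otimes(\sigma\circ\alpha_{\det S}).
\]
This is a representation of $\Jac$, and its submodules correspond to those of $\sigma$. We regard its vectors as functions of $(b,m)$. For a function $\phi$ on $J$ we write $\phi|_S$ for $\phi(S,b,t)$, regarded as a function of $b$ and $m=\det(S,b,t)$.

Let $S\in J'(E)$ be totally positive. The Fourier--Jacobi coefficient $\FJ_S(F)$ of $F\in\CF_\kappa$ is a finite sum of products of theta series with forms $g(\tau/\det S)$, where $g\in\HC_k$ \cite{I1,KY1}. Such sums are identified $\Jac(E)$-equivariantly with the vectors of $\HC_k[S]$. Under this identification the value of $\FJ_S(F)$ at a rational point $(b,m)$ is $A_F(S,b,t)$. The same holds for modular forms which are not cuspidal, with $\HC_k$ replaced by all Hilbert modular forms of weight $k$.

\section{Local lifts}\label{sec:local}

Fix a finite place $v$ and put $\rho=1+d(r-1)/2$. For a character $\chi$ of $E_v^\times$, let $I(\chi)$ be the space of smooth functions on $G(E_v)$ with $f(ung)=\chi(\nu(u))|\nu(u)|^\rho f(g)$ for $u\in M$, $n\in N$. Write the Siegel Weyl element as $w=w'w_1$, where $w'$ involves the first $r-1$ indices.

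The Fourier transform of $X\mapsto f(wn(X))$ is a distribution invariant under an open subgroup of $M(E_v)$. Its restriction to $J^\times(E_v)$ is therefore a locally constant function $\phi_f$. The group $LN$ acts on these functions by
\begin{equation}\label{eq:geom}
(n(X)\phi)(B)=\psi_v((B,X))\phi(B),\qquad (l\phi)(B)=\phi(l^{-1}B).
\end{equation}
The stalk of $I(\chi)$ at $B\in J^\times(E_v)$ has dimension one \cite{Kar}. It is thus identified with $\C$ by $f\mapsto\phi_f(B)$, and $H_B(E_v)$ acts trivially on it.

Define a character $\gamma_S$ of the torus of $\tilde G_1$ by $(\omega_S(\hh(a))\theta)(0)=\gamma_S(a)|a|^{d(r-1)/2}\theta(0)$. Put $\mu_S=(\chi\gamma_S^{-1})\circ\alpha_{\det S}^{-1}$. On the metaplectic torus, $\alpha_s$ multiplies genuine characters by the Hilbert symbol $(s,\cdot)_v$. Hence
\begin{equation}\label{eq:mu}
\mu_S=\begin{cases}\chi\eta^{r-1}& d\ge2,\\ \chi\gamma_{1}^{-1}& d=1,\ r\text{ even},\\ \chi\cdot((-1)^{(r-1)/2}\det S,\cdot)_v& d=1,\ r\text{ odd},\end{cases}
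\end{equation}
where $\gamma_1$ belongs to the identity matrix. We call the last line the \emph{odd Siegel case}. In all other cases $\mu_S$ does not depend on $S$.

The next lemma is a form of the computation in \cite{I1,IY,KY2}.

\begin{lm}\label{lm:FJ}
For every nondegenerate $S$ there is a $\Jac(E_v)$-map $\beta_S:I(\chi)\to I_1(\mu_S)[S]$ such that $\phi_f|_S$ is the function attached to $\beta_Sf$.
\end{lm}

\begin{proof}
For $j\in\Jac(E_v)$, let $f_S(j)$ be the value at $S$ of the Fourier transform of $X'\mapsto f(w'n(X')j)$ on $J'(E_v)$. The element $w'$ commutes with $G_1$, and conjugates the off-diagonal block $\{n(x):x\in C_v^{r-1}\}$ into $L$. So $f_S$ transforms on the left by $\psi_v((S\oplus0,\cdot))$ under $N$, and by $\chi(a)|a|^\rho$ under $\hh(a)$. By the Stone--von Neumann theorem, the smooth functions with this property form $\omega_S\otimes I_1(\chi\gamma_S^{-1})$. Here $\theta\otimes f_1$ corresponds to $ug\mapsto(\omega_S(ug)\theta)(0)f_1(g)$, for $u\in U$, $g\in G_1$.

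The value of this function at $w_1n(x)n_1(z)$ is a constant depending on $S$ times
\[
f_1(w_1n_1(z))\int\theta(b)\,\psi_v\big((b,x)+zS^{-1}[b]\big)\,db .
\]
Its Fourier transform in $(x,z)$ is $\theta(b)\,\xi_{f_1}(m/\det S)$. On the other hand, the Fourier transform of $f_S(w_1n(x)n_1(z))$ is $\phi_f|_S$. Finally, composition with $\alpha_{\det S}$ identifies $I_1(\mu_S)\circ\alpha_{\det S}$ with $I_1(\chi\gamma_S^{-1})$. Up to a constant, it rescales the variable of $\xi$ by $\det S$.
\end{proof}

\begin{cor}\label{cor:FJ}
Let $V\subset I(\chi)$ be a submodule, equipped with a $G(E_v)$-map to the modular forms of weight $\kappa$. For totally positive $S$, the map $\FJ_S$ on $V$ factors through $\beta_S$. In particular, the Hilbert modular forms occurring in $\FJ_S(V)$ generate at $v$ a module whose constituents are among those of $I_1(\mu_S)$.
\end{cor}

\begin{proof}
If $\beta_Sf=0$, then $f$ vanishes in the stalk at every nondegenerate $(S,b,t)$. The Hilbert modular forms in $\FJ_S(f)$ are then constants of positive weight, hence zero.
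\end{proof}

For the rest of this section we exclude the odd Siegel case.

\begin{defn}\label{defn:local}
Let $J(\sigma_v)=\{B\in J(E_v):\det B\in\Omega(\sigma_v)\}$. Let $LN$ act on $L^2(J(\sigma_v))$ by \eqref{eq:geom}, and let $G_1$ act on each fibre $\phi|_S$ through $\sigma_v[S]$. If these operators extend to a unitary representation of $G(E_v)$, we call its space of smooth vectors $\Pi(\sigma_v)$ the \emph{local lift} of $\sigma_v$.
\end{defn}

A change of Kirillov model multiplies by a function of $\det B$ of absolute value one. So the isomorphism class of $\Pi(\sigma_v)$ depends only on $\sigma_v$.

\begin{lm}\label{lm:irr}
Suppose that $\Pi(\sigma_v)$ exists. It is irreducible unless $d=1$ and $\Omega(\sigma_v)$ is a single square class. In that case it is a sum of inequivalent irreducible representations, one for each isometry class in $J(\sigma_v)$.
\end{lm}

\begin{proof}
A projector commuting with $P$ is multiplication by the indicator function of a union $Y$ of $M$-orbits. Since $\sigma_v[S]$ is irreducible, the projector commutes with $G_1$ exactly when each fibre lies inside or outside $Y$.

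If $d\ge2$, every orbit meets the fibre $S=1$. Let $d=1$. If $B,B'$ have different determinant classes, then $B\oplus(-B')$ has anisotropic kernel of dimension $2$. So $B$ and $B'$ have a common subform of rank $r-1$. This connects all orbits as soon as two determinant classes occur. If only one occurs, each fibre lies in a single orbit. The resulting summands are inequivalent because their stalks have disjoint supports.
\end{proof}

Now let $v$ be good and $\sigma_v\subset I_1(\mu_v)$ spherical. Define $\chi_v$ from $\mu_v$ by \eqref{eq:mu}. By Plancherel, $f\mapsto\phi_f$ identifies the completion of $I(\chi_v)$ with $L^2(J(E_v))$. By Lemma \ref{lm:FJ}, the subspace $L^2(J(\sigma_v))$ is invariant. So $\Pi(\sigma_v)$ exists, and it is an irreducible summand of $I(\chi_v)$. Put
\begin{equation}\label{eq:L}
\mathcal L_v=\begin{cases}\displaystyle\prod_{j=1}^{r-1}\frac{L(1+dj/2,\sigma_v,\Ad\otimes\eta^j)}{L(1+dj/2,\eta_v^j)}&d\ge2,\\[3ex]
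\displaystyle L\Big(\frac{r+1}2,\pi_v\Big)\prod_{j=1}^{r/2-1}\frac{L(2j+1,\pi_v,\Ad)}{\zeta_v(2j+1)}&d=1,\end{cases}
\qquad \delta_v=\frac{|(G/P)(\mathbb F_q)|}{q^{\dim J}(1+q^{-1})}.
\end{equation}
For $d=1$, $\pi$ is the Shimura--Waldspurger lift of $\sigma$ to $\mathrm{PGL}_2$. Its additive character is chosen so that $I_1(\chi\gamma_1^{-1})$ corresponds to $\pi(\chi,\chi^{-1})$ at every place.

\begin{lm}\label{lm:sph}
There is a spherical vector $\phi_v^\circ\in\Pi(\sigma_v)$, supported in $J(\oo_v)$, with the following properties.
\begin{enumerate}
\item If $S$ is unimodular, then $\phi_v^\circ|_S$ is the tensor product of the indicator function of the integral $b$ with $\xi_v^\circ$. Thus $\phi_v^\circ(B)=\xi_v^\circ(\det B)$ if $B$ has corank at most $1$.
\item $\|\phi_v^\circ\|^2=\delta_v\mathcal L_v=1+O(q^{-3/2})$.
\item There is a constant $A$, independent of $v$, such that $|\phi^\circ_v(B)|\le|\det B|_v^{-A}$ if $B$ is not unimodular. Every $\phi\in\Pi(\sigma_v)$ has bounded support and is $O(|\det B|_v^{-A})$.
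\end{enumerate}
\end{lm}

\begin{proof}
Let $f\in I(\chi_v)$ and $f_1\in I_1(\mu_v)$ be the spherical vectors with value $1$ at the identity. For unimodular $S$, the $\Jac(\oo_v)$-fixed vectors of $I_1(\mu_v)[S]$ form the line described in (i). The proof of Lemma \ref{lm:FJ} gives $\phi_f(1\oplus t)=b_v\xi_{f_1}(t)$, where $b_v$ is the Siegel series of the identity matrix of size $r-1$:
\[
b_v=\begin{cases}\prod_{j=1}^{r-1}\big(1-\mu_v\eta^j(\varpi)q^{-1-dj/2}\big)&d\ge2,\\[1ex]
\big(1-\chi_v(\varpi)q^{-(r+1)/2}\big)\prod_{j=1}^{r/2-1}\big(1-\chi_v(\varpi)^2q^{-2j-1}\big)&d=1.\end{cases}
\]
The first formula follows by induction on the size from the same identity, since $\xi_{f_1}(1)=1-\mu_v(\varpi)q^{-1}$. For the second see \cite{Ki}.

Put $\xi^\circ_v=\xi_{f_1}/\|f_1\|$ and $\phi_v^\circ=\phi_f/(b_v\|f_1\|)$. As $\phi^\circ_v(1)\ne0$, the spherical line lies in the summand $\Pi(\sigma_v)$. Every unimodular $B$ is $L(\oo_v)$-equivalent to $1\oplus\det B$, which fixes the scalar in (i) for every unimodular $S$. Part (ii) follows from $\|f\|^2=|(G/P)(\mathbb F_q)|q^{-\dim J}$, $\|f_1\|^2=1+q^{-1}$ and $|b_v|^{-2}=\mathcal L_v$.

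Diagonalization shows that the $M(\oo_v)$-orbit of an integral $B$ contains $B+4\varpi(\det B)J(\oo_v)$. Averaging over this ball expresses $\phi_f(B)$ as the Fourier integral of $f(wn(X))$ over the dual lattice. As $|f(wn(X))|\le1$, this proves the first bound in (iii). For a general vector one uses a congruence subgroup of $M(\oo_v)$.
\end{proof}

\section{Construction of the lift}\label{sec:construction}

We exclude the odd Siegel case. Let $\sigma\subset\HC_k$ be spherical outside $\Sigma$. Put $J_\Sigma(\sigma)=\prod_{v\in\Sigma}J(\sigma_v)$ and $\Pi^\Sigma=\bigotimes'_{v\notin\Sigma}\Pi(\sigma_v)$, with spherical vector $\phi^\circ$. In analogy with \eqref{eq:c}, and with $m=\det B$ in the convention for the primed product, define
\begin{equation}\label{eq:lift}
\Lambda_\sigma(\otimes\phi_v)(Z)=\sum_{B\in J^+}(\det B)^{(k-1)/2}\,c_\sigma(\det B)\,{\prod_v}'\phi_v(B)\ \epx{(B,Z)}.
\end{equation}

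\begin{prop}\label{prop:exist}
Formula \eqref{eq:lift} defines an injective map $C_c^\infty(J_\Sigma(\sigma))\otimes\Pi^\Sigma\to\CF_\kappa^*$, which commutes with $G(\A_f^\Sigma)$ and with $(LN)(E_\Sigma)$.
\end{prop}

\begin{proof}
\emph{Convergence.} Only $B$ in a lattice occur, and $m=\det B$ lies in a compact subset of $\Omega_\Sigma(\sigma)$. For such $m$ we have $c_\sigma(m)=A_g(m)$, where the components of $g$ are indicator functions at $\Sigma$ and at the places where $m$ is not a unit, and are spherical elsewhere. Outside a fixed finite set of places we may use the indicator function of $\oo_v\cap\Omega(\sigma_v)$, which has Iwahori level. Then $g$ has bounded norm and level $O(N_{E/\Q}m)$. The trivial estimate for Fourier coefficients bounds $c_\sigma(m)$ by a power of $N_{E/\Q}m$. By Lemma \ref{lm:sph}(iii) the coefficients of \eqref{eq:lift} have polynomial growth, so the series is holomorphic.

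\emph{Modularity.} The map $\Lambda_\sigma$ commutes with $L(E)$ and $N(E)$. After partitioning the support and translating by $L(E)$, we may assume that $\det S\ne0$ on the support of the component $\phi_\Sigma$ at $\Sigma$. Consider the group
\[
\Gamma=\{\gamma\in G(E):\ \Lambda_\sigma(\phi_\Sigma\otimes\gamma\phi)=\Lambda_\sigma(\phi_\Sigma\otimes\phi)|_\kappa\gamma^{-1}\text{ for all }\phi\in\Pi^\Sigma\}.
\]
Call a rational element \emph{small} if it is sufficiently close to $1$ at $\Sigma$. Small elements of $L(E)$ and $N(E)$ lie in $\Gamma$.

By \eqref{eq:c} and Lemmas \ref{lm:FJ} and \ref{lm:sph}(i), the part of \eqref{eq:lift} with given $S$ is the function attached to
\begin{equation}\label{eq:FJlift}
{\bigotimes_v}\ \phi_v|_S\ \in\ \sigma[S].
\end{equation}
The vectors $\phi_\Sigma|_S$ are all fixed by one open subgroup of $G_1(E_\Sigma)$. Indeed, they form a finite set of functions, and $S$ stays in a compact set of nondegenerate matrices. The element $n_1(z)$ acts by $\psi(zt)$. The element $\bar n_1(z)$ acts on $\sigma$ as $\bar n_1(z\det S)$, and on $\omega_S$ as the Fourier multiplier $\psi(-zS[x])$. So both act trivially for $z$ near $0$, uniformly in $S$, and such elements generate an open subgroup. Since $\beta_S$ is equivariant at the places outside $\Sigma$, small elements of $G_1(E)$ lie in $\Gamma$.

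Small elements of $L(E)$ are Zariski dense in $L$, and the opposite unipotent radical $\bar N$ is an irreducible $L$-module. Hence $\bar N(E)$ is spanned by finitely many conjugates of $\bar n_1(E)$ under $L(E)\cap\Gamma$, and its small elements lie in $\Gamma$. Every small element of $G(E)$ is a product $\bar n\,l\,\hh(a)\,n$ of small elements, so it lies in $\Gamma$. It follows that $\Lambda_\sigma(\phi_\Sigma\otimes\phi)$ is invariant under a congruence subgroup. The equivariance follows by strong approximation.

\emph{Cuspidality.} Let $V$ be the $G(\A_f)$-module of modular forms generated by the image, and fix $v\notin\Sigma$. At $v$ it is a sum of copies of $\Pi(\sigma_v)$. Constant terms of Hilbert modular forms of weight $k\ge2$ lie in non-unitary principal series, which have no constituent in common with $I_1(\mu_v)$. By Corollary \ref{cor:FJ}, no form in $V$ has a nonzero coefficient of rank $r-1$.

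Suppose that $j\le r-2$ is the largest singular rank which occurs in $V$. Siegel's operator then produces a form of degree $j+1$ with a nonzero coefficient of rank $j$ and none of rank $j+1$. One of its theta components is a nonzero constant of weight $\kappa-dj/2>0$, which is absurd. Thus $V\subset\CF_\kappa$, and $V\subset\CF_\kappa^*$ by Lemma \ref{lm:inv}(ii).

\emph{Injectivity.} Let $\phi_\Sigma\neq0$, and choose a totally positive $S$ with $\phi_\Sigma|_S\ne0$. Since $\Pi(\sigma_v)\supset C_c^\infty(J(\sigma_v))$, we can choose the other components so that \eqref{eq:FJlift} is nonzero. As $\Pi^\Sigma$ is irreducible, the kernel is zero.
\end{proof}

\section{Characterization of the Maass space}\label{sec:char}

\begin{prop}\label{prop:char}
In the odd Siegel case, $\CF_\kappa^*=0$. In all other cases, let $F\in\CF^*_\kappa$ be fixed by $K^\Sigma$, and let $D\subset J^\times(E_\Sigma)$ be compact and open. Then $1_DF$ is a finite sum of forms $\Lambda_\sigma(\phi_\Sigma\otimes\phi^\circ)$, with $\sigma$ spherical outside $\Sigma$ and $\phi_\Sigma\in C_c^\infty(J_\Sigma(\sigma))$.
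\end{prop}

It is enough to prove the second statement for one neighbourhood $D$ of each point $B_0\in J^\times(E_\Sigma)$. The proofs for $d\ge2$ and $d=1$ are different.

\subsection{The case $d\ge2$}

We need a nonvanishing statement in the spirit of \cite{BD}.

\begin{lm}\label{lm:corank}
If $0\neq F\in\CF_\kappa$ is fixed by $K^\Sigma$, then $A_F(B)\ne0$ for some $B$ of corank at most $1$ at every $v\notin\Sigma$.
\end{lm}

\begin{proof}
Choose $B$ with $A_F(B)\ne0$ whose largest corank $c$ outside $\Sigma$ is minimal, and suppose that $c\ge2$. By strong approximation for $L$, we may assume that $B$ is diagonal modulo $\varpi$, with the non-units last, at each $v\notin\Sigma$ where it is not unimodular. Its minor $S$ has corank at most $c-1$ at these places. At the other places $S$ has corank at most $1$, since otherwise $\det B\equiv0$. We shall find $B'=(S,b,t)$ with $A_F(B')\ne0$ whose corank is at most that of $S$ at every $v\notin\Sigma$ where $S$ is not unimodular. Elsewhere $B'$ has corank at most $1$, so this contradicts the choice of $B$.

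Let $v$ be such a place, and let $x\in\HC_k[S]$ be nonzero and fixed by $\Jac(\oo_v)$. After a change of coordinates by $L'(\oo_v)$, write $S=S_1\oplus S_2$, where $S_1$ is unimodular and the size of $S_2$ is the corank of $S$. Then $\omega_S=\omega_{S_1}\otimes\omega_{S_2}$ at $v$. The vector $x$ is the product of the indicator function of the integral $b_1$ with a vector $x_2$ fixed by $G_1(\oo_v)$. On $x_2$ the element $n_1(z)$ acts by $\psi_v(zt_2)$, where
\[
t_2=t-S_1^{-1}[b_1]=S_2^{-1}[b_2]+m/\det S .
\]
Thus $t_2$ is integral on the support. If it is never a unit there, then $x_2$ is fixed by $n_1(\varpi^{-1})$ and $G_1(\oo_v)$, which generate $G_1(E_v)$. Then $t_2=0$ on the support. This is impossible, because $x_2$ is locally constant in $b_2$.

So multiplication by the indicator function of $t_2\in\oo_v^\times$ does not kill $x$. It preserves invariance at the other places. Starting from $x=\FJ_S(F)$, apply it at each of the finitely many places in turn, and take $B'$ in the support of the result. The principal minor of $B'$ formed from $S_1$ and the last index has the unit determinant $t_2\det S_1$, as required.
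\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:char} for $d\ge2$]
Translating by $L(E_\Sigma)$, we may assume that $B_0=1\oplus t_0$. Let $K\subset L(E_\Sigma)$ be a compact open subgroup fixing $F$, and let $D_1\subset E_\Sigma^\times$ be a compact open neighbourhood of $t_0$. Put $D=K\cdot(1\oplus D_1)$, and replace $F$ by $1_DF$.

The numbers $A_F(1\oplus m)$ are the coefficients of a theta component $g\in\HC_k$ of $\FJ_1(F)$. It is spherical outside $\Sigma$, and its coefficients are supported in $D_1$. Write $g=\sum_\sigma\xi_\sigma\otimes\xi^\circ$ with $\xi_\sigma\in C_c^\infty(D_1\cap\Omega_\Sigma(\sigma))$, and put
\[
F'=\sum_\sigma\Lambda_\sigma\big((1_D\cdot\xi_\sigma\circ\det)\otimes\phi^\circ\big).
\]
Let $B\in J^+\cap D$ have corank at most $1$ outside $\Sigma$. By Lemma \ref{lm:sph}(i), $A_{F'}(B)=A_g(\det B)$. At a good place every unit is a norm from $C_v$. So $B$ lies in the orbit of $1\oplus\det B$ under $K\times\prod_{v\notin\Sigma}L(\oo_v)$, and Lemma \ref{lm:inv}(i) gives $A_F(B)=A_g(\det B)$ too. Lemma \ref{lm:corank} shows that $F=F'$.
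\end{proof}

\subsection{The Siegel case}

Now let $d=1$.

\begin{lm}\label{lm:satake}
Let $\Pi\subset\CF_\kappa^*$ be irreducible, and let $v$ be any finite place at which $\Pi_v$ has a vector $\phi_0\neq0$ fixed by $\mathrm{Sp}_{2r}(\oo_v)$. Then $\Pi_v$ is the spherical constituent of some $I(\chi_v)$.
\end{lm}

\begin{proof}
We may use an additive character of conductor $\oo_v$ to label stalks.

\emph{Step 1.} The functionals $F\mapsto A_{uF}(B')$, with $u\in M(E_v)$ and $B'\in J^+$, separate the vectors of a copy of $\Pi_v$ in $\Pi$. Each factors through the stalk at a nondegenerate $B$ and is invariant under $\mathrm{SO}(B)$. It is even invariant under $\mathrm O(B)$. Indeed, the stalk is spanned by the $M$-translates of $\phi_0$, and every lattice in a quadratic space over $E_v$ has an automorphism of determinant $-1$.

Let $B_2$ be a nondegenerate binary form, $s\in\mathrm O(B_2)$ and $x\in\Pi_v$. Any $B$ near $0\oplus B_2$ is carried to a form $B''\oplus B_2$, which is fixed by $s$, by an element of $M$ so close to $1$ that it fixes $x$ and $sx$. So all our functionals at such $B$ kill $sx-x$. Hence $\mathrm O(B_2)$ acts trivially on the stalk of $\Pi_v$ at $0\oplus B_2$. Let $\Pi'$ be the Jacquet module of $\Pi_v$ for the Levi subgroup $\mathrm{GL}_1^{r-2}\times\mathrm{Sp}_4$. Its stalk at $B_2$ is a quotient of that stalk, so $\mathrm O(B_2)$ acts trivially there too.

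\emph{Step 2.} For a representation $R$ of $\mathrm{Sp}_4(\mathbb F_q)$, let $R^\flat$ be the eigenspace of the Siegel unipotent radical for the character attached to the form $xy$. Let $s$ interchange $x$ and $y$. First take for $R$ the vectors of $\Pi'$ fixed by the principal congruence subgroup of $\mathrm{Sp}_4(\oo_v)$. By Hensel's lemma, the vectors of $R^\flat$ are supported on a single orbit of the principal congruence subgroup of $\mathrm{GL}_2(\oo_v)$. So $R^\flat$ injects into the stalk at $B_2=\varpi^{-1}xy$, and $s$ acts trivially on it.

The permutation modules on the Lagrangian planes and on the lines of $\mathbb F_q^4$ decompose into irreducibles as $1+R_0+R_1$ and $1+R_0+R_2$. For the first, the $\flat$-space is a line on which $s$ acts trivially. For the second, it has a basis indexed by the two isotropic lines of $xy$, which $s$ interchanges. Therefore $s$ acts nontrivially on $R_2^\flat$, and $R_2$ does not occur in $R$.

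Let $I$ be the Iwahori subgroup, and $T_1,\dots,T_r$ the generators of the finite Hecke algebra, with $T_r$ attached to the long root. The representation $R_2$ corresponds to the character $T_{r-1}=-1$, $T_r=q$. By \cite{Bo}, $\Pi_v^I$ is identified with the Iwahori-fixed vectors of $\Pi'$. So $\Pi_v^I$ has no nonzero vector with these two eigenvalues.

\emph{Step 3.} In Bernstein's presentation, $\Pi_v^I=\C[x_1^{\pm1},\dots,x_r^{\pm1}]\phi_0$ and
\begin{equation}\label{eq:bern}
(T_i-q)\,p\,\phi_0=\frac{q-y_i}{y_i-1}\,(p-s_ip)\,\phi_0
\end{equation}
for Laurent polynomials $p$. Here $s_i$ is the simple reflection, $y_i=x_i/x_{i+1}$ for $i<r$, and $y_r=x_r$. Take
\[
p=(x_{r-1}-qx_r)(1-qx_{r-1}^{-1}x_r^{-1}).
\]
The second factor is $s_{r-1}$-invariant. So $p\phi_0$ lies in the image of $T_{r-1}-q$, and $T_{r-1}p\phi_0=-p\phi_0$. Also $p$ is $s_r$-invariant, so $T_rp\phi_0=qp\phi_0$. By Step 2, $p\phi_0=0$. Thus every weight $(x_1,\dots,x_r)$ of $\Pi_v^I$ satisfies
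\begin{equation}\label{eq:wt}
x_{r-1}=qx_r^{\pm1}.
\end{equation}

The generalized eigenspace for the permutation orbit of a weight is a module for the Hecke algebra of $\mathrm{GL}_r$, generated by a spherical vector. It has the irreducible spherical module as a quotient. By Zelevinsky \cite{Ze}, that module is induced from one-dimensional modules, attached to a partition of the $x_i$ into segments $(q^ay,\dots,qy,y)$. So every shuffle of these segments is a weight. If $y,y'$ are the last entries of two of the segments, then \eqref{eq:wt} applies to both $(y,y')$ and $(y',y)$. This forces $yy'=q$.

Suppose that there are at least three segments. Then all end in the same $y$, and $y^2=q$. Since $y\ne1,q$, applying \eqref{eq:bern} to the annihilator of $\phi_0$ shows that inverting the last entry of a shuffle gives another weight. In it $y^{-1}=y/q$ occurs once and has the least absolute value, while $y$ occurs at least twice. So both $y^{-1}$ and $y$ end segments of the new weight, contradicting $yy'=q$.

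There are therefore at most two segments. If there are two, inverting the second attaches it to the end of the first. In either case the Satake parameter is a single segment, which is the parameter of some $I(\chi_v)$.
\end{proof}

\begin{lm}\label{lm:parity}
Let $\Pi\subset\CF^*_\kappa$ be irreducible. Then $r$ is even. Let $v$ be as in Lemma \ref{lm:satake}, with $\psi_v$ of conductor $\oo_v$. Then $\chi_v$ is unitary, and every $\sigma$ occurring in a Fourier--Jacobi coefficient of $\Pi$ has $\sigma_v\cong I_1(\chi_v\gamma_1^{-1})$.
\end{lm}

\begin{proof}
Suppose that $r$ is odd. An index $B$ occurring in $\Pi$ has subforms $S,S'$ of rank $r-1$ in different determinant classes. Let $\sigma$ and $\sigma'$ occur in $\FJ_S(\Pi)$ and $\FJ_{S'}(\Pi)$. By Corollary \ref{cor:FJ} and \eqref{eq:mu}, their inducing characters differ at almost all places by a nontrivial quadratic Hecke character $\epsilon$. For partial $L$-functions this gives
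\[
L(s,\sigma',\Ad)\,L(s,\epsilon)=L(s,\sigma,\Ad\otimes\epsilon)\,\zeta(s).
\]
At $s=1$ the left side is holomorphic, because $\sigma'$ is cuspidal. The right side has a pole, because $L(s,\sigma,\Ad\otimes\epsilon)$ does not vanish there. So $r$ is even.

Now $\sigma_v$ is a tempered constituent of $I_1(\chi_v\gamma_1^{-1})$. If $\chi_v$ is not unitary, then $\sigma_v$ is special, and we may take $\chi_v=\epsilon_v|\cdot|^{-1/2}$ with $\epsilon_v$ unramified and $\epsilon_v^2=1$. The spherical vector of $I(\chi_v)$ is then the Siegel--Weil section of a self-dual quadratic lattice of rank $r$. For $f$ in the module it generates, $\phi_f$ is supported on one isometry class. So the determinants of all indices occurring in $\Pi$ lie in one square class of $E_v$. But $\FJ_S(\Pi)$ projects onto $\sigma[S]$ for some $S$, and a special representation is generic for all square classes but one \cite{Wa}. This is a contradiction.
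\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:char} for $d=1$]
Lemma \ref{lm:parity} settles odd $r$. Let $r$ be even. We may assume that $F$ lies in an eigenspace $\EE$ of the Hecke operators outside $\Sigma$ on $(\CF^*_\kappa)^{K^\Sigma}$. By Lemmas \ref{lm:satake}, \ref{lm:parity} and \ref{lm:irr}, $\EE$ generates $\EE\otimes\Pi^\Sigma$, where $\Pi^\Sigma=\bigotimes'_{v\notin\Sigma}I(\chi_v)$.

Let $X$ be the set of $\sigma\subset\HC_k$ with $\sigma_v\cong I_1(\chi_v\gamma_1^{-1})$ outside $\Sigma$, and put $c=\sum_{\sigma\in X}c_\sigma$. The stalks of $I(\chi_v)$ are lines, so there are linear forms $C_B$ on $\EE$ with
\[
A_{F\otimes\phi}(B)=C_B(F)\,{\prod_{v\notin\Sigma}}'\phi_v(B).
\]
By Corollary \ref{cor:FJ} and Schur's lemma, $\FJ_S(F\otimes\phi)=x_S(F)\otimes\bigotimes_{v\notin\Sigma}\phi_v|_S$ for a $\Jac(E_\Sigma)$-map $x_S:\EE\to\bigoplus_{\sigma\in X}\sigma_\Sigma[S]$. By (F2) the target is a space of scalar functions of $(b,m)$, and
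\begin{equation}\label{eq:star}
C_{S\oplus t}(F)=c(m)\,x_S(F)(0,m),\qquad m=t\det S.
\end{equation}

Let $\mathcal B$ be the set of $B\in J^+$ with $B=uB_0$ for some $u\in M(E_\Sigma)$. Let $\ell_B$ be the span of $C_B\circ u$ in the dual of the stalk $\EE_{B_0}$. It is unchanged if $(B,u)$ is translated by $M(E)$, so we may take $B$ diagonal. It is also independent of $u$. Indeed $\mathrm{SO}(B)(E_\Sigma)$ fixes $C_B$, and the reflections $\hh(-1)\in G_1(E_v)$ multiply \eqref{eq:star} by scalars.

The $\ell_B$ separate the points of $\EE_{B_0}$. For if $F$ is nonzero in this stalk and is fixed by a compact open subgroup $K\subset M(E_\Sigma)$, then it has a nonzero coefficient in $KB_0$.

Call $B,B'\in\mathcal B$ \emph{adjacent} if they are rationally equivalent to $S\oplus t$ and $S\oplus t'$ with the same $S$. Then $t'/t$ is a square in $E_\Sigma$. Applying the torus of $G_1(E_\Sigma)$ to \eqref{eq:star}, we see that $\ell_B=\ell_{B'}$ provided $c(\det B)$ and $c(\det B')$ are nonzero.

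Now let $B=S\oplus t$ and $B'$ be any two elements of $\mathcal B$ with $\ell_B,\ell_{B'}\ne0$. Let $T$ be the finite set of $v\notin\Sigma$ at which $S$ or $B'$ is not unimodular. Since $\Omega(\sigma_v)=E_v^\times$ for $v\in T$, (F1) provides $m''$ with $c(m'')\ne0$ such that $m''/\det B$ is a square at $\Sigma$ and $m''/\det B'$ is a non-square at each $v\in T$. The form $B''=S\oplus(m''/\det S)$ is adjacent to $B$.

We claim that $B''$ is adjacent to $B'$. At a finite place where $m''/\det B'$ is not a square, $B''\oplus(-B')$ has Witt index $r-1$. At every other place $B''\cong B'$. This is clear at $\Sigma$ and at infinity. Outside $\Sigma\cup T$, both forms are then isometric to unimodular forms of the same determinant. By the Hasse--Minkowski theorem, $B''\oplus(-B')$ has Witt index at least $r-1$ over $E$. So $B''$ and $B'$ have a common subform of rank $r-1$, as claimed.

Hence $\ell_B=\ell_{B''}=\ell_{B'}$, and $\dim\EE_{B_0}\le1$. If this stalk is not zero, then \eqref{eq:star} shows that $B_0\in J_\Sigma(\sigma)$ for some $\sigma\in X$. By Proposition \ref{prop:exist} the stalk is spanned by a lift. So $F$ differs from a lift by a form which is killed by $1_D$ for some neighbourhood $D$ of $B_0$.
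\end{proof}

\section{Petersson norm}\label{sec:norm}

We again exclude the odd Siegel case. Let $\EE\ne0$ be an eigenspace of the Hecke operators outside $\Sigma$ on $(\CF^*_\kappa)^{K^\Sigma}$. Let $X$ be the set of $\sigma$, spherical outside $\Sigma$, whose lifts $\Lambda_\sigma(\phi_\Sigma\otimes\phi^\circ)$ lie in $\EE$. The Satake parameter of $I(\chi_v)$ determines a unitary $\chi_v$ up to inversion. So the members of $X$ agree outside $\Sigma$, and the sets $J_\Sigma(\sigma)$ are disjoint by (F2). Let $J_X$ be their union.

By Propositions \ref{prop:exist} and \ref{prop:char}, each $F\in\EE$ determines a unique locally constant function $\phi_F$ on $J_X$ such that
\begin{equation}\label{eq:phiF}
1_DF=\sum_{\sigma\in X}\Lambda_\sigma(1_{D\cap J_\Sigma(\sigma)}\phi_F\otimes\phi^\circ)
\end{equation}
for all compact open $D\subset J^\times(E_\Sigma)$. On the positive cones at infinity put
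\[
\phi_\infty(B)=(\det B)^{(k-1)/2}\epx{i\operatorname{tr}B},\qquad\xi_\infty(m)=m^{(k-1)/2}\epx{im}.
\]

\begin{prop}\label{prop:norm}
For $F\in\EE$ we have
\[
\langle F,F\rangle=\frac{\|\phi_\infty\|^2}{\|\xi_\infty\|^2}\,\|\phi_F\|^2\prod_{v\notin\Sigma}\|\phi_v^\circ\|^2 .
\]
\end{prop}

We use the following version of Wintner's mean value theorem.

\begin{lm}\label{lm:mean}
Let $p_\infty$ be continuous and rapidly decreasing on $E_\infty$. Let $p_\Sigma\in L^1(E_\Sigma)$ be invariant under a compact open subgroup $W\subset E_\Sigma^\times$. For $v\notin\Sigma$ let $p_v$ be $\oo_v^\times$-invariant and supported in $\oo_v$, and suppose that $\sum_v\|p_v-1_{\oo_v}\|_1<\infty$. Put $p=p_\Sigma\prod p_v$. Then
\[
\lim_{y\to0^+}y^{[E:\Q]}\sum_{s\in E^\times}p_\infty(ys)p(s)=\int p_\infty\int p_\Sigma\prod_{v\notin\Sigma}\int p_v .
\]
\end{lm}

\begin{proof}
Write $p_v=\sum_{j\ge0}e_v(j)1_{\varpi^j\oo_v}$. Then $\sum_j|e_v(j)|q^{-j}\le1+O(\|p_v-1_{\oo_v}\|_1)$. Hence $p=\sum_xe(x)1_{xW'}$, where $W'=W\times\prod_{v\notin\Sigma}\oo_v$, the $x$ are finite ideles, and $\sum|e(x)||x|<\infty$. For a single $1_{xW'}$ the assertion concerns Riemann sums. These are $O(|x|)$ uniformly in $y$, because a fractional ideal $\mathfrak a$ has $O(R^{[E:\Q]}/N\mathfrak a)$ nonzero points of size at most $R$. Dominated convergence finishes the proof.
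\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:norm}]
\emph{Step 1: reduction to a sum over $S$.} Let $a(y)\in M(E_\infty)$ be the element, central in the Levi factor attached to $U$, which moves the base point to $iY$ with $Y=\mathrm{diag}(y,\dots,y,1)$. The translates by $a(y)$ of any closed $U$-orbit are expanding horospheres as $y\to0$. They equidistribute in $G(E)\backslash G(\A)$, by mixing \cite{KM}. The function $|F|^2$ on this quotient is bounded. Writing $[H]=H(E)\backslash H(\A)$, dominated convergence gives
\begin{equation}\label{eq:equi}
\langle F,F\rangle=\lim_{y\to0}\int_{[L']}\int_{[\Jac]}|F(jla(y))|^2\,dj\,dl .
\end{equation}

For a function $\phi$ on $J$, put $\mathcal N_\phi(S)=\iint|\phi(S,b,t)|^2\,db\,dt$. Let $\mathcal N_\Sigma$, $\mathcal N_v$ and $\mathcal N_{\infty,y}$ be these functions for $\phi_F$, for $\phi_v^\circ$, and for $(\det Y)^{\kappa/2}(\det B)^{(k-1)/2}\epx{i(B,Y)}$. Let $\mathcal N_y$ be their product on $J'(\A)$. Integrating out $b$ and $t$ shows that
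\[
\mathcal N_{\infty,1}(S)=\mathrm{const}\cdot(\det S)^{k-1+d/2}\epx{2i\operatorname{tr}S},\qquad \mathcal N_{\infty,y}(S)=y^{[E:\Q]\dim J'}\mathcal N_{\infty,1}(yS).
\]

Letting $D$ exhaust $J^\times(E_\Sigma)$ in \eqref{eq:phiF} and using \eqref{eq:FJlift}, we get
\begin{equation}\label{eq:FJF}
\FJ_S(F)=\phi_F|_S\otimes\bigotimes_{v\notin\Sigma}\phi^\circ_v|_S .
\end{equation}
The Petersson norm on $[\Jac]$ of a theta series times a cusp form is the $L^2$-norm of the Schwartz function times the Petersson norm of the cusp form. The latter is the adelic Kirillov norm divided by $\|\xi_\infty\|$. The factors $|\det S|_v$ relating $dm$ to $dt$ have product $1$. Parseval's identity in $S$ therefore gives
\[
\int_{[\Jac]}|F(jla(y))|^2dj=\|\xi_\infty\|^{-2}\sum_S\mathcal N_y(l^{-1}S).
\]

\emph{Step 2: the mass formula.} Let $p_\Sigma$, $p_v$ and $p_\infty$ be the densities of the push-forwards of $\mathcal N_\Sigma$, $\mathcal N_v$ and $\mathcal N_{\infty,1}$ under the determinant. The function $p_\infty$ is continuous and rapidly decreasing. Put $p=p_\Sigma\prod p_v$ and $y'=y^{r-1}$. Siegel's mass formula, in Weil's form \cite{We}, states that
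\begin{equation}\label{eq:mass}
\int_{[L']}\sum_S\mathcal N_y(l^{-1}S)\,dl=(y')^{[E:\Q]}\sum_{s\in E^\times}p_\infty(y's)\big(p(s)\pm p^\varepsilon(s)\big).
\end{equation}
The term $p^\varepsilon$ is absent if $d\ge2$ or $r=2$, because the stabilizers are then simply connected or trivial. For $d=1$ and $r\ge4$ the stabilizers have Tamagawa number $2$, and rational classes obey the product formula for Hasse invariants. In that case $p^\varepsilon$ is formed like $p$ after multiplying by the Hasse invariants $\varepsilon_v(S)$, and the sign is their product at infinity. We normalize $\varepsilon_v$ by the even Clifford algebra. It is then invariant under scaling, since $r-1$ is odd.

\emph{Step 3: local estimates.} Let $v\notin\Sigma$. In $J'(\oo_v)$, the set where $\det S$ has valuation $1$ has volume $q^{-1}+O(q^{-3/2})$, and the set where it has valuation at least $2$ has volume $O(q^{-2})$. By Lemma \ref{lm:sph}(i), $\mathcal N_v=1$ on unimodular $S$. If $\det S$ has valuation $1$, then all but a proportion $O(q^{-1})$ of the integral $(b,t)$ give a unimodular $B$. So $\mathcal N_v(S)\ge1-O(q^{-1/2})$ there. Thus the negative part of $\mathcal N_v-1_{J'(\oo_v)}$ has integral $O(q^{-3/2})$. Its total integral is $O(q^{-3/2})$ by Lemma \ref{lm:sph}(ii). Therefore
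\begin{equation}\label{eq:L1}
\|\mathcal N_v-1_{J'(\oo_v)}\|_1=O(q^{-3/2}).
\end{equation}

The functions $p_v$ and $p_v^\varepsilon$ are $\oo_v^\times$-invariant. For $d\ge2$, use the elements $\mathrm{diag}(x,1,\dots,1,x^{-1})$ of $L(\oo_v)$, since every unit is a norm. For $d=1$, use also the identity $\phi^\circ_v(aB)=\phi_v^\circ(B)$ for units $a$, together with the fact that $r-1$ is odd. The same diagonal elements show that $p_\Sigma$ is invariant under an open subgroup. The push-forward of $1_{J'(\oo_v)}$ is likewise $\oo_v^\times$-invariant. So \eqref{eq:L1} and the volumes above give $\|p_v-1_{\oo_v}\|_1=O(q^{-3/2})$.

Let $d=1$ and $r\ge4$. On the matrices whose determinant has valuation $1$, $\varepsilon_v$ records whether the unimodular part is split. It takes each sign with probability $\frac12+O(q^{-1})$. Hence $\int|p^\varepsilon_v|\le1-q^{-1}+O(q^{-3/2})$.

\emph{Step 4: conclusion.} Suppose first that $\|\phi_F\|<\infty$. Bound $|p^\varepsilon|$ by keeping $|p_v^\varepsilon|$ at finitely many places and using $p_v$ at the others. Since $\sum q^{-1}$ diverges, Lemma \ref{lm:mean} shows that $p^\varepsilon$ contributes nothing to the limit of \eqref{eq:mass}. By the same lemma, this limit is $\|\phi_\infty\|^2\|\phi_F\|^2\prod\|\phi_v^\circ\|^2$. With \eqref{eq:equi} this is the proposition.

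In general, apply the same computation to the truncations of $\mathcal N_\Sigma$ to the sets where $\det S$ lies in a compact open subset of $E_\Sigma^\times$ and $\mathcal N_\Sigma$ is below a given bound. Each gives a lower bound for $\langle F,F\rangle$. So $\|\phi_F\|$ is finite.
\end{proof}

\section{The Maass lift}\label{sec:main}

We can now state and prove the main result.

\begin{thm}\label{thm:main}
Assume \eqref{eq:weight}. If $d=1$ and $r$ is odd, then $\CF^*_\kappa=0$. In all other cases the following hold, where $\sigma$ runs over the irreducible submodules of $\HC_k$.
\begin{enumerate}
\item The local lift $\Pi(\sigma_v)$ of Definition \ref{defn:local} exists and is admissible for every finite $v$. It is irreducible apart from the exception in Lemma \ref{lm:irr}.
\item The Fourier series \eqref{eq:lift} defines a $G(\A_f)$-equivariant embedding $\Lambda_\sigma$ of $\Pi(\sigma)=\bigotimes'_v\Pi(\sigma_v)$ into $\CF_\kappa$.
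\item $\CF_\kappa^*=\bigoplus_\sigma\Lambda_\sigma(\Pi(\sigma))$, and this representation is multiplicity free.
\item Let $0\ne g=\otimes\xi_v\in\sigma$ and $F=\Lambda_\sigma(\otimes\phi_v)$, with $\xi_v=\xi_v^\circ$ and $\phi_v=\phi_v^\circ$ outside $\Sigma$. Then
\[
\frac{\langle F,F\rangle}{\langle g,g\rangle}=\frac{\|\phi_\infty\|^2}{\|\xi_\infty\|^2}\ \prod_{v\in\Sigma}\frac{\|\phi_v\|^2}{\|\xi_v\|^2}\ \prod_{v\notin\Sigma}\delta_v\mathcal L_v ,
\]
where the Euler factors are those of \eqref{eq:L}.
\end{enumerate}
\end{thm}

\begin{proof}
The odd Siegel case is part of Proposition \ref{prop:char}. Otherwise let $\EE$ and $X$ be as in Section \ref{sec:norm}. By Proposition \ref{prop:norm}, $F\mapsto\phi_F$ is a constant multiple of an isometry from $\EE$ into $L^2(J_X)$. By Proposition \ref{prop:exist} its image contains $C_c^\infty(J_X)$. We thus obtain a unitary representation of $G(E_\Sigma)$ on $L^2(J_X)$. Its smooth vectors are exactly the $\phi_F$, because $\EE$ is admissible.

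The group $LN$ acts by \eqref{eq:geom}. We claim that $x\in G_1(E_\Sigma)$ acts fibrewise, that is, $\phi_{xF}|_S=x(\phi_F|_S)$. Equations \eqref{eq:phiF} and \eqref{eq:FJF} extend by $G(\A_f^\Sigma)$-equivariance from $\phi^\circ$ to all of $\Pi^\Sigma$. Choosing a vector of $\Pi^\Sigma$ with nonzero fibre at $S$ proves the claim for totally positive rational $S$. These are dense in $J'(E_\Sigma)$. Suppose that $\phi_F$ has compact support on which $\det S\ne0$. Then the right side of the claim is continuous in $S$ with values in $L^2$, and the left side is pointwise locally constant. So the claim holds for all nondegenerate $S$. Such $\phi_F$ are dense, and both actions are unitary, so the claim follows.

Consequently each summand $L^2(J_\Sigma(\sigma))=\widehat\bigotimes_{v\in\Sigma}L^2(J(\sigma_v))$ is invariant. The generators of $G(E_v)$ act on its $v$-th factor as in Definition \ref{defn:local}. This proves (i). Part (ii) now follows from \eqref{eq:phiF}, and (iv) from Proposition \ref{prop:norm} and Lemma \ref{lm:sph}(ii).

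As $\Sigma$ and $\EE$ vary, we obtain the decomposition in (iii). If $\sigma$ and $\sigma'$ differ at infinitely many places, their lifts have different Satake parameters. If they are distinct and agree outside $\Sigma$, the stalks of their lifts at $\Sigma$ have disjoint supports in $J^\times(E_\Sigma)$. Together with Lemma \ref{lm:irr}, this gives multiplicity one.
\end{proof}

\subsection{The level of the lift}

Where $\sigma_v$ is spherical and $v$ is good, one takes $\phi_v=\phi_v^\circ$. At good places dividing the level there is a simpler choice. In degree two it is the choice behind the Maass relations of level $N$ in \cite{Ib,BK,Vu}, in which divisors not prime to $N$ are omitted.

\begin{prop}\label{prop:level}
Let $v$ be good and let $\mathfrak n\subset\varpi\oo_v$ be a nonzero ideal. Suppose that $0\ne\xi\in\sigma_v$ transforms under $\Gamma_0(\mathfrak n)\subset\mathrm{SL}_2(\oo_v)$ by a character $\lambda$ of the upper left entry modulo $\mathfrak n$. Then
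\[
\phi(B)=1_{J(\oo_v)}(B)\,\xi(\det B)
\]
is a nonzero vector of $\Pi(\sigma_v)$. It transforms by $\lambda\circ\nu$ under the inverse image of $P(\oo_v/\mathfrak n)$ in $G(\oo_v)$.
\end{prop}

\begin{proof}
The matrices in $J(\oo_v)$ whose determinant has valuation $j$ have volume $O(q^{-j})$, by the evaluation of $\int|\det|^s$ in \cite[Chapter 10]{Ig}. So $\phi\in L^2$. It is nonzero because $\xi$ is supported in $\oo_v$. It is fixed by $L(\oo_v)$ and $N(\oo_v)$.

For integral $S$, the fibre $\phi|_S$ equals $\int_{\oo_v}n_1(z)x\,dz$, where $x\in\sigma_v[S]$ is the tensor product of the indicator function of the integral $b$ with $\xi$. Both factors of $x$ are fixed by $\bar n_1(\mathfrak n)$. The element $\hh(a)$ multiplies $x$ by $\lambda(a)$ for $a\in\oo_v^\times$, because the dependence on $S$ cancels as in \eqref{eq:mu}. For $c\in\mathfrak n$ and $z\in\oo_v$ put $a=1+cz$. Then
\[
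\bar n_1(c)\,n_1(z)=n_1(z/a)\,\hh(a^{-1})\,\bar n_1(c/a),
\]
and $z\mapsto z/a$ is a measure-preserving bijection of $\oo_v$. So $\phi$ is fixed by $\bar n_1(\mathfrak n)$, and transforms by $\lambda$ under $\hh(\oo_v^\times)$. These groups, together with $L(\oo_v)$ and $N(\oo_v)$, generate the group in question.
\end{proof}

\subsection{Two consequences}

\begin{cor}\label{cor:siegel}
Let $F$ be a cusp form of weight $\kappa\ge(r+3)/2$ for $\mathrm{Sp}_{2r}(\Z)$, with $r\ge2$. Suppose that its Fourier coefficient at $T$ depends only on the genus of $T$. If $r$ is odd, then $F=0$. If $r$ is even, then $F$ is a linear combination of Ikeda lifts of eigenforms of weight $2\kappa-r$ for $\mathrm{SL}_2(\Z)$.
\end{cor}

\begin{proof}
Since $G(\Q)=P(\Q)G(\Z)$, the form $F$ lies in $\CF_\kappa^*$. This settles odd $r$. Let $r$ be even and $F\ne0$. Then $\kappa$ is even, because changing the sign of one variable preserves the genus and multiplies the coefficient by $(-1)^\kappa$.

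We may assume that $F$ is an eigenform in $\CF^*_\kappa$. Let $\sigma$ occur in one of its Fourier--Jacobi coefficients. Lemma \ref{lm:parity} applies at every prime, including $2$. It shows that the Shimura--Waldspurger lift of $\sigma$ has components $\pi(\chi_p,\chi_p^{-1})$, all unramified. So that lift belongs to an eigenform of level one and weight $2\kappa-r$. The Ikeda lift \cite{I2} of this eigenform is nonzero and has the same Satake parameters as $F$. It lies in $\CF_\kappa^*$ by Lemma \ref{lm:inv}(ii), so it is proportional to $F$ by Theorem \ref{thm:main}(iii).
\end{proof}

\begin{cor}
Let $d\ge2$, and let $v$ be a good place, split in $C$ if $d=r=2$. Let $\Pi\subset\CF_\kappa$ be irreducible, and suppose that $\Pi_v$ is a subquotient of some $I(\chi)$. Then $\Pi=\Lambda_\sigma(\Pi(\sigma))$ for a unique $\sigma$, and $\Pi$ occurs exactly once in $\CF_\kappa$.
\end{cor}

\begin{proof}
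For every $B\in J^+$, the group $H_B(E_v)$ is not compact and acts trivially on the stalk of $\Pi_v$ at $B$. By Lemma \ref{lm:inv}(ii), every copy of $\Pi$ in $\CF_\kappa$ lies in $\CF_\kappa^*$. Now apply Theorem \ref{thm:main}.
\end{proof}

In particular, a holomorphic cuspidal representation of $E_{7,3}$ of weight $\kappa$ which has the Satake parameter of a lift at a single good place is a lift.

\end{document}
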